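\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}
\usepackage{fullpage}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\bias}{bias}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Approximate duality and locally decodable codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
All known constant-query locally decodable codes of subexponential length are built from matching vector families. We show that for every fixed modulus~$m$, such a family in~$\Z_m^n$ has size at most $\exp(\tilde O(\sqrt n))$. The previous bound for general~$m$ was $\exp(O(n/\log n))$. It follows that the resulting codes need length $\exp((\log k)^{2-o(1)})$ to encode~$k$ symbols.

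The same proof establishes the approximate duality conjecture, up to a polylogarithmic factor in the exponent: if the inner product of two sets in~$\Z_m^n$ has bias at least~$e^{-b}$, then it is constant on a pair of subsets of density $\exp(-\tilde O(\sqrt{nb}))$. Both results come from an inverse theorem for random walks on abelian groups of bounded exponent. If a walk of~$T$ steps hits some point with probability~$e^{-\ell}$, then a single step lands in some coset of size~$e^{O(\ell)}$ with probability $\exp(-\ell/T^{1-o(1)})$.
\end{abstract}

\section{Introduction}

A locally decodable code (LDC) allows any one symbol of a message to be recovered from a few symbols of a corrupted codeword~\cite{KT}. The main problem about these codes is how long they must be when the number of queries is constant. Bri\"et, Dvir and Gopi~\cite{BDG} recast this problem in terms of ``outlaw'' distributions, whose sample means converge unusually slowly, with a view to both new constructions and new lower bounds. So far, however, there is only one known way to get constant-query codes of subexponential length, namely the matching vector method of Yekhanin~\cite{Yek} and Efremenko~\cite{Efr}. This paper concerns the limits of that method.

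\begin{definition}[Locally decodable code]
Let~$\F$ be a finite field. A map $C:\F^k\to\F^N$ is a \emph{$q$-query LDC} if there are $\delta,\eta>0$ and, for each $i\in[k]$, a randomized algorithm with the following property. For every $a\in\F^k$ and every word within Hamming distance~$\delta N$ of~$C(a)$, the algorithm reads at most~$q$ coordinates of the word, chosen non-adaptively, and returns~$a_i$ with probability at least $\frac12+\eta$.
\end{definition}

\begin{definition}[Matching vector family]
Vectors $u_1,\dots,u_k,v_1,\dots,v_k\in\Z_m^n$ form a \emph{matching vector family} of size~$k$ if $\ip{u_i}{v_j}=0$ holds exactly when $i=j$.
\end{definition}

Given such a family and an element $\gamma\in\F$ of multiplicative order~$m$, one encodes $a\in\F^k$ by the table of values of $x\mapsto\sum_i a_i\gamma^{\ip{u_i}{x}}$. This is an $m$-query LDC of length $N=m^n$. The same families give the two-server private information retrieval scheme of Dvir and Gopi~\cite{DG}, whose communication is~$O(n)$.

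\paragraph{Known results}
For arbitrary binary LDCs with $q\ge3$ queries and constant $\delta,\eta$, the best lower bounds are $N\ge\tilde\Omega(k^{q/(q-2)})$~\cite{KdW,AGKM,BHKL,JM}.\footnote{The notation $\tilde O(f)$ and $\tilde\Omega(f)$ suppresses powers of~$\log f$.} When~$m$ is a fixed prime power, matching vector families have size polynomial in~$n$. For $m=6$, Grolmusz~\cite{Gro} found families of size $\exp(\Omega(\log^2n/\log\log n))$. Upper bounds for composite~$m$ were first studied in~\cite{DGY}. Bhowmick, Dvir and Lovett~\cite{BDL} showed that the polynomial Freiman--Ruzsa conjecture implies $k\le\exp(O(n/\log n))$ for fixed~$m$, which gives $N\ge k^{\Omega(\log\log k)}$. That conjecture has since been proved by Gowers, Green, Manners and Tao~\cite{GGMT1,GGMT2}. Subexponential bounds on~$k$ are now known for the special class of $3$-restricted families (see~\cite{Sar} and the references there). To our knowledge, the bound of~\cite{BDL} had remained the best one for general families.

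\subsection{Lower bounds from approximate duality}

Our main result is a subexponential bound for every modulus.

\begin{theorem}[Main theorem]\label{thm:mv}
For every integer $m\ge2$ there is a constant~$C$ such that, for $n\ge2$, every matching vector family in~$\Z_m^n$ has size at most $\exp\big(C\sqrt n\,(\log 2n)^{C}\big)$.
\end{theorem}

The resulting bound for codes does not depend on how they are decoded. Call a linear map $C:\F^k\to\F^N$ an \emph{inner-product code modulo~$m$} if there are an integer~$n$ with $m^n\le N$, vectors $u_i,x_y\in\Z_m^n$ and functions $\phi_y:\Z_m\to\F$ such that
\[
C(a)_y=\sum_{i=1}^k a_i\,\phi_y\big(\ip{u_i}{x_y}\big)\qquad\text{for all $a\in\F^k$ and $y\in[N]$.}
\]
This class contains the codes of~\cite{Yek,Efr} and their binary versions.

\begin{theorem}\label{thm:codes}
Fix~$m$ and~$q$. If an inner-product code modulo~$m$ is a $q$-query LDC, then its length satisfies $N\ge\exp\big(\tilde\Omega(\log^2k)\big)$.
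\end{theorem}

We obtain no new bound for LDCs outside this class, and a large gap remains between Theorem~\ref{thm:mv} and Grolmusz's construction.

\paragraph{Approximate duality}
Let $\omega=e^{2\pi i/m}$. Two sets $U,V\subseteq\Z_m^n$ are \emph{approximately dual} if $|\E_{u\in U,v\in V}\,\omega^{\ip uv}|$ is large. This notion was introduced by Ben-Sasson and Ron-Zewi~\cite{BZ} to construct two-source extractors. It was later applied to the log-rank conjecture~\cite{BLZ} and to matching vectors~\cite{BDL}. The \emph{approximate duality conjecture}, stated for $m=2$ in~\cite{Lov}, says that bias~$e^{-b}$ forces the inner product to be constant on subsets of density $\exp(-O(\sqrt{nb}))$. Vectors of Hamming weight about~$\sqrt n$ show that this would be optimal for constant~$b$. The density obtained from the Freiman--Ruzsa theorem in~\cite{BLZ,BDL} is $\exp(-O(n/\log n))$. We prove the conjecture up to a polylogarithmic factor.

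\begin{theorem}[Approximate duality]\label{thm:duality}
For every integer $m\ge2$ there is a constant~$C$ such that the following holds. Let $b\ge1$ and let $U,V\subseteq\Z_m^n$ satisfy $|\E_{u\in U,v\in V}\,\omega^{\ip uv}|\ge e^{-b}$. Then there are $U'\subseteq U$ and $V'\subseteq V$ such that $\ip uv$ is constant on $U'\times V'$ and
\[
\frac{|U'|}{|U|},\ \frac{|V'|}{|V|}\ \ge\ \exp\Big(-C\sqrt{nb}\,\log^C(3+n/b)\Big).
\]
\end{theorem}

All three theorems follow from the next one, in which~$\mu^{*T}$ denotes the distribution of the sum of~$T$ independent samples from~$\mu$.

\begin{theorem}[Inverse theorem for random walks]\label{thm:walk}
For every integer $m\ge2$ there is a constant~$C$ such that the following holds. Let~$G$ be a finite abelian group with $mG=0$, let~$\mu$ be a probability distribution on~$G$ and let $T\ge2$. Suppose that $\mu^{*T}(x)\ge e^{-\ell}$ for some $x\in G$. Then there is a coset~$\Gamma$ of a subgroup of~$G$ such that
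\[
|\Gamma|\le e^{C\ell}\qquad\text{and}\qquad\mu(\Gamma)\ge\exp\Big(-\frac{C\ell\,(\log 2T)^C}{T}\Big).
\]
\end{theorem}

Conversely, any coset~$\Gamma$ gives a point of probability at least $\mu(\Gamma)^T/|\Gamma|$. So the theorem is optimal apart from the constant and the power of~$\log T$.

\subsection{Techniques}

\paragraph{From bias to random walks}
If~$U$ and~$V$ have bias~$e^{-b}$, then alternating sums of~$2t$ random elements from each have bias at least~$e^{-4t^2b}$. When~$t$ is a small multiple of~$\sqrt{n/b}$, one of the two walks must therefore be far from uniform. Theorem~\ref{thm:walk} then places an $\exp(-\tilde O(n/t))$ fraction of~$U$ or of~$V$ in a coset whose dimension is smaller by a constant factor. Repeating this step gives Theorems~\ref{thm:mv}--\ref{thm:duality}. The iteration follows the outline of~\cite{BLZ,BDL}.

\paragraph{From random walks to subgroups}
To prove Theorem~\ref{thm:walk}, we pass from sums of~$T$ steps to sums of~$T/m$ steps, then to~$T/m^2$ steps, and so on. At each stage we factor out a subgroup so that the entropy of the sum falls by a factor of almost exactly~$m$. Losing a constant factor at each stage, as a direct use of the Freiman--Ruzsa theorem would, costs a power of~$T$ overall.

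The closest earlier result is due to Cohen~\cite{Coh}. He showed that a set $A\subseteq\F_2^n$ with $|A+A|\le|A|^{2-\eta}$ has a large intersection with a coset of size~$|A|^{O_\eta(1)}$. We share his strategy of comparing the fraction of entropy lost under addition by a variable, by its sums and by its fibres. The $m\times m$ array used for this comparison is from~\cite{GGMT2}. Our version, Proposition~\ref{prop:step}, has two features that the application needs. First, it achieves relative loss~$O(1/R)$ at cost~$e^{O(R)}$. Second, it applies to any exchangeable sequence, which matters because the steps of a walk become dependent when we condition on its endpoint. We remove most of this dependence by revealing some of the steps, as in correlation rounding~\cite{RT}.

\subsection{Organization}
Section~\ref{sec:prelims} collects facts about entropy. Section~\ref{sec:step} proves Proposition~\ref{prop:step}, and Section~\ref{sec:walk} iterates it to prove Theorem~\ref{thm:walk}. Theorem~\ref{thm:duality} is proved in Section~\ref{sec:duality}. Theorems~\ref{thm:mv} and~\ref{thm:codes} are proved in Section~\ref{sec:codes}.

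\section{Preliminaries}\label{sec:prelims}

Fix $m\ge2$. By a \emph{group} we mean a finite abelian group~$G$ with $mG=0$. Implied constants depend only on~$m$, except in Section~\ref{sec:codes}, where they may also depend on~$q$. Logarithms are natural and random variables take finitely many values. We write $H$, $I$ and $D(\cdot\|\cdot)$ for entropy, mutual information and relative entropy. For a subgroup~$K$, we regard $X+K$ as a random element of~$G/K$.

The \emph{total correlation} of $Z_1,\dots,Z_r$ is $\sum_iH(Z_i)-H(Z_1,\dots,Z_r)$. It is the least relative entropy of their joint distribution with respect to a product distribution. By data processing, it does not increase when the~$Z_i$ are replaced by functions of disjoint blocks of them.

The Ruzsa distance between two $G$-valued variables is $d[X;Y]=H(X'-Y')-\frac12H(X)-\frac12H(Y)$, where $X',Y'$ are independent copies of $X,Y$. Let~$U_K$ be uniform on~$K$. We use the following two results from~\cite[Theorem~1.3]{GGMT2} and~\cite[Lemma~A.2]{GGMT1}.

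\begin{theorem}[Entropic Freiman--Ruzsa theorem]\label{thm:pfr}
For any $G$-valued random variables $X,Y$ there is a subgroup~$K$ with $d[X;U_K]=O(d[X;Y])$.
\end{theorem}

\begin{lemma}[Entropic Balog--Szemer\'edi--Gowers lemma]\label{lem:bsg}
Let $A,B$ be jointly distributed $G$-valued random variables and let $Z=A+B$. Then
\[
\sum_z\Pr[Z=z]\;d\big[(A\mid Z=z);(B\mid Z=z)\big]\le 3I(A;B)+2H(Z)-H(A)-H(B).
\]
\end{lemma}

We have $d[X;U_K]=H(X+K)+\frac12(\log|K|-H(X))$ and $H(X)\le H(X+K)+\log|K|$. Hence
\begin{equation}\label{eq:pfr}
H(X+K)\le 2d[X;U_K]\qquad\text{and}\qquad\log|K|\le H(X)+2d[X;U_K].
\end{equation}

\begin{definition}[Coverable variable]
A group-valued random variable~$Z$ is \emph{$(a,b)$-coverable given~$\Theta$} if there is a random coset~$\Gamma$ of a random subgroup such that $Z\in\Gamma$ always, $I(Z;\Gamma\mid\Theta)\le a$ and $\E\log|\Gamma|\le b$.
\end{definition}

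We always sample~$\Gamma$ from its conditional distribution given $(Z,\Theta)$, using new independent randomness. If $\Gamma_1,\dots,\Gamma_r$ are sampled in this way from $(Z_1,\Theta_1),\dots,(Z_r,\Theta_r)$, then
\begin{equation}\label{eq:covers}
I(\vec Z;\vec\Gamma\mid\vec\Theta)=H(\vec\Gamma\mid\vec\Theta)-\sum_iH(\Gamma_i\mid Z_i,\Theta_i)\le\sum_iI(Z_i;\Gamma_i\mid\Theta_i).
\end{equation}
In particular, sums, differences and tuples of variables that are coverable given~$\Theta$ are coverable given~$\Theta$, and the parameters add.

\begin{lemma}\label{lem:cover}
Let $\theta=3I(A;B\mid\Theta)+2H(A+B\mid\Theta)-H(A\mid\Theta)-H(B\mid\Theta)$. Then~$A$ is $\big(O(\theta),\,H(A\mid\Theta)+O(\theta)\big)$-coverable given~$\Theta$.
\end{lemma}

\begin{proof}
All quantities are averages over the values of~$\Theta$, so we may assume that~$\Theta$ is constant. (For the same reason, the group may depend on~$\Theta$.) Let $Z=A+B$. Expanding gives $\theta=I(A;B)+I(A;Z)+I(B;Z)$, so $I(A;Z)\le\theta$. For each~$z$, apply Theorem~\ref{thm:pfr} to $(A\mid Z=z)$ and $(B\mid Z=z)$ to get a subgroup~$K_z$, and set $\Gamma=A+K_Z$. By Lemma~\ref{lem:bsg} and~\eqref{eq:pfr},
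\[
H(\Gamma\mid Z)=O(\theta)\qquad\text{and}\qquad\E\log|\Gamma|\le H(A)+O(\theta).
\]
Finally, $I(A;\Gamma)\le I(A;Z)+H(\Gamma\mid Z)=O(\theta)$.
\end{proof}

\section{From exchangeable sequences to subgroups}\label{sec:step}

A sequence of random variables is \emph{exchangeable} if its distribution is invariant under permutations. Say that~$W$ is \emph{drawn from} a fixed set of its terms if~$W$ is a function of those terms and of a random seed that is independent of the sequence. We call the other terms \emph{fresh}. The fresh terms are exchangeable conditionally on each value of~$W$.

\begin{proposition}\label{prop:step}
For every integer $R\ge1$ there is an integer $Q=e^{O(R)}$ such that the following holds. Let $X_1,\dots,X_Q$ be an exchangeable sequence in a group~$G$ and let $h=H(X_1+\dots+X_m)$. Then there are a variable~$W$ drawn from $X_1,\dots,X_{Q-1}$ and a subgroup~$K$ determined by~$W$ such that
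\[
\E\log|K|\le Qh\qquad\text{and}\qquad H(X_Q+K\mid W)\le\big(1+O(1/R)\big)\frac hm.
\]
\end{proposition}

If $h=0$ we can take $W=(X_1,\dots,X_{m-1})$ and $K=0$, so assume that $h>0$. Put
\[
M=m^R,\qquad\eta=h/M^2,\qquad\tau=M\eta=h/M.
\]
Let $\beta\ge1$ be a constant that will be fixed in the proof of Lemma~\ref{lem:key}, and let~$Q$ be a large enough constant multiple of~$M^5$. We first choose~$W$ and~$K$ so that neither can usefully be enlarged.

\begin{lemma}\label{lem:stable}
There are a variable~$W$ drawn from $X_1,\dots,X_p$, for some $p\le Q-2M$, and a subgroup~$K$ determined by~$W$, with the following properties.
\begin{enumerate}
\item We have $\E\log|K|\le Qh$, and $H(X+K\mid W)\le h$ for every fresh term~$X$.
\item Let~$W'$ consist of~$W$ together with a function of~$W$, of at most~$M$ fresh terms and of a new seed. Let $K'\supseteq K$ be a subgroup determined by~$W'$ with $\E\log|K'/K|\le\beta M^2h$. If~$S$ is a sum of~$m^j$ other fresh terms, where $0\le j\le R$, then
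\begin{equation}\label{eq:stable}
H(S+K'\mid W')\ge H(S+K\mid W)-\eta.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $W=(X_1,\dots,X_{m-1})$ and $K=0$. Then $H(X\mid W)\le h$ for fresh~$X$. Let~$S_j$ be a sum of~$m^j$ fresh terms and consider
\[
\Phi=\sum_{j=0}^RH(S_j+K\mid W).
\]
By exchangeability, $\Phi$ does not depend on which fresh terms are used. Initially $\Phi\le2Mh$. Whenever the second property fails, replace $(W,K)$ by a pair $(W',K')$ that violates it. By exchangeability we may assume that~$W'$ uses the first~$M$ fresh terms. No summand of~$\Phi$ increases and one falls by more than~$\eta$, so there are at most $2Mh/\eta=2M^3$ replacements. Together they use at most~$2M^4$ terms and give $\E\log|K|\le2\beta M^5h$.
\end{proof}

Fix such~$W$ and~$K$. For the rest of this section, \emph{all terms are read modulo~$K$, and all entropies and covers are conditional on~$W$.} Thus any function of at most~$M$ fresh terms has entropy at most~$Mh$. Taking $j=0$ and $K'=K$ in~\eqref{eq:stable} and using the chain rule, we also see that
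\begin{equation}\label{eq:tc}
\text{any $M$ fresh terms have total correlation at most~$\tau$.}
\end{equation}

\begin{definition}[Sources]
A \emph{source of depth~$d$} is a pair $\bY=(Y\mid\Theta)$ of functions of~$m^d$ fresh terms, built by the following rules. The source of depth~$0$ is $\bX=(X\mid\emptyset)$, where~$X$ is a fresh term. Given a source~$\bY$ of depth $d<R$, evaluate it on~$m$ disjoint blocks of fresh terms to get \emph{copies} $(Y_1,\Theta_1),\dots,(Y_m,\Theta_m)$. Then
\begin{align*}
\bY^+&=\big(Y_1+\dots+Y_m\ \big|\ \Theta_1,\dots,\Theta_m\big),\\
\bY^-&=\big((Y_1,\dots,Y_m)\ \big|\ \Theta_1,\dots,\Theta_m,\ Y_1+\dots+Y_m\big)
\end{align*}
are sources of depth~$d+1$. We write $H(\bY)=H(Y\mid\Theta)$, and $\bY^{+-}$ for $(\bY^+)^-$.
\end{definition}

If~$\bY$ has depth~$d$, then~$Y$ takes values in $(G/K)^e$ for some $e\le m^d$. Each of its coordinates is a sum of~$m^j$ distinct fresh terms for some $j\le d$.

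\begin{lemma}\label{lem:chain}
Every source~$\bY$ of depth less than~$R$ satisfies
\[
mH(\bY)-\tau\le H(\bY^+)+H(\bY^-)\le mH(\bY)\qquad\text{and}\qquad H(\bY^+)\ge H(\bY)-\tau.
\]
\end{lemma}

\begin{proof}
By the chain rule, $H(\bY^+)+H(\bY^-)=H(\vec Y\mid\vec\Theta)$, which is at most $mH(\bY)$. The lower bound holds because $H(\vec Y,\vec\Theta)\ge mH(Y,\Theta)-\tau$ by~\eqref{eq:tc}, while $H(\vec\Theta)\le mH(\Theta)$. Given the sum, $Y_m$ is determined by the other~$Y_i$. So $H(\bY^-)\le(m-1)H(\bY)$, and the last inequality follows.
\end{proof}

The next lemma is the main step. It says that the two operations fail to commute by an amount that controls~$H(\bY^{+--})$.

\begin{lemma}\label{lem:key}
There is a constant $c\in(0,1]$ such that every source~$\bY$ of depth at most $R-3$ satisfies
\[
H(\bY^{+-})\ge H(\bY^{-+})+c\,H(\bY^{+--})-\tau.
\]
\end{lemma}

\begin{proof}
Take an array of copies $(Y_{ij},\Theta_{ij})$ of~$\bY$, indexed by $i,j\in\Z_m$. Let~$P$ be the vector of row sums and~$P'$ the vector of column sums. Let~$\Theta^*$ consist of all the~$\Theta_{ij}$ together with the total $\sum_{i,j}Y_{ij}$. Both $(P\mid\Theta^*)$ and $(P'\mid\Theta^*)$ are copies of~$\bY^{+-}$, up to the order of the entries of~$\Theta^*$. Each row, given its sum and its~$\Theta_{ij}$, is a copy of~$\bY^-$, and the rows add up to~$P'$. Hence $H(\bY^{-+})=H(P'\mid P,\Theta^*)$ and
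\[
\iota:=H(\bY^{+-})-H(\bY^{-+})=I(P;P'\mid\Theta^*).
\]
It suffices to show that $H(\bY^{+--})\le O(\iota)+\tau$.

We first cover~$P$. Call $w:\Z_m^2\to\Z_m$ \emph{balanced} if it takes every value~$m$ times, and let $Z_w=\sum_{i,j}w(i,j)Y_{ij}$. Any two balanced functions differ by a permutation of the array. So the distribution of $(Z_w,\Theta^*)$ is the same for all balanced~$w$, up to the order of the entries of~$\Theta^*$. The functions $i$, $j$ and $i+j$ are balanced. Therefore
\[
A=\sum_{i,j}iY_{ij},\qquad B=\sum_{i,j}jY_{ij}
\]
and $A+B$ have the same entropy given~$\Theta^*$. Since~$A$ is a function of~$P$ and~$B$ is a function of~$P'$, we also have $I(A;B\mid\Theta^*)\le\iota\le Mh$. By Lemma~\ref{lem:cover}, the variable~$A$, and hence every~$Z_w$ with~$w$ balanced, is $(O(\iota),O(Mh))$-coverable given~$\Theta^*$. The sum of row~$a$ equals $Z_w-B$ for the balanced function $w(i,j)=j+1_{i=a}$. It follows that~$P$ is $(O(\iota),O(Mh))$-coverable given~$\Theta^*$.

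Now take copies $(P_1,\Theta^*_1),\dots,(P_m,\Theta^*_m)$ of~$\bY^{+-}$, sample their covers $\Gamma_1,\dots,\Gamma_m$, and let $\Sigma=P_1+\dots+P_m$. Since~$\Sigma$ is a function of~$\vec P$, the chain rule and~\eqref{eq:covers} give
\begin{align}
H(\bY^{+--})=H(\vec P\mid\vec\Theta^*,\Sigma)
&\le I(\vec P;\vec\Gamma\mid\vec\Theta^*)+H(\vec P\mid\vec\Gamma,\Sigma)\notag\\
&\le O(\iota)+\sum_{l=1}^mH(P_l\mid\vec\Gamma,\Sigma).\label{eq:split}
\end{align}
Each~$P_l$ lies in $(G/K)^e$, where $me\le M$. Fix~$l$ and let $W'=(W,(\Gamma_{l'})_{l'\ne l})$. The set $\sum_{l'\ne l}\Gamma_{l'}$ is a coset of a subgroup $L\subseteq(G/K)^e$, and $W'$ and~$\Sigma$ together determine $P_l+L$. Let $K'/K$ be the sum of the~$e$ coordinate projections of~$L$. Then
\[
\E\log|K'/K|\le e\cdot m\cdot O(Mh)\le\beta M^2h
\]
for a suitable constant~$\beta$. The implied constant here comes only from Lemma~\ref{lem:cover}, so we may fix~$\beta$ in this way. Each coordinate~$S$ of~$P_l$ is a sum of~$m^j$ fresh terms that were not used to generate~$W'$. So~\eqref{eq:stable} gives
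\[
H(S\mid\vec\Gamma,\Sigma)\le H(S\mid S+K',W')\le H(S)-H(S+K'\mid W')\le\eta.
\]
The last sum in~\eqref{eq:split} is therefore at most $me\eta\le\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $r_i=(1-c/2m)^i$ and $J_i=\lceil 2m/(cr_i)\rceil$. Define $d_0=1$ and $e_0=0$, and then
\[
d_{i+1}=d_i+J_i+2,\qquad e_{i+1}=m(e_i+2).
\]
We claim that for all $i\ge0$, every source~$\bY$ of depth at most $R-d_i$ satisfies
\begin{equation}\label{eq:claim}
H(\bY^-)\le r_i\,mH(\bY)+e_i\tau.
\end{equation}
For $i=0$ this follows from Lemma~\ref{lem:chain}. Assume it for~$i$ and let~$\bY$ have depth at most $R-d_{i+1}$. Put $\bY_0=\bY$ and $\bY_{j+1}=\bY_j^+$. For $0\le j\le J_i+1$, define
\[
a_j=\frac{H(\bY_j)}{m^j},\qquad s_j=\frac{H(\bY_j^-)}{m^{j+1}},\qquad f_j=\frac{H(\bY_j^{--})}{m^{j+2}}.
\]
Lemma~\ref{lem:chain} gives $a_{j+1}+s_j\le a_j$ and $a_1\ge(a_0-\tau)/m$. In particular $s_1+\dots+s_{J_i}\le a_1\le a_0$, so there is an $l\in[J_i]$ with $s_l\le cr_ia_0/(2m)$.

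Let $j<l$. Applying Lemma~\ref{lem:key} to~$\bY_j$ and Lemma~\ref{lem:chain} to~$\bY_j^-$, we get
\[
s_{j+1}\ge s_j-f_j+cf_{j+1}-2\tau/m^{j+2}.
\]
Summing over $j<l$ gives
\[
s_0\le s_l+f_0+(1-c)\sum_{j=1}^{l-1}f_j+\tau.
\]
The induction hypothesis applied to~$\bY_j^-$ says that $f_j\le r_is_j+e_i\tau/m^{j+2}$. Hence
\begin{align*}
s_0&\le s_l+r_i\big(s_0+(1-c)a_1\big)+(e_i+1)\tau\\
&\le s_l+r_i(a_0-ca_1)+(e_i+1)\tau\\
&\le\Big(1-\frac{c}{2m}\Big)r_ia_0+(e_i+2)\tau.
\end{align*}
Multiplying by~$m$ proves~\eqref{eq:claim} for~$i+1$.

Take the largest~$i$ with $d_i\le R$. Since $d_i$ is within a constant factor of~$1/r_i$, we have $r_i=O(1/R)$ and $i=O(\log 2R)$. Thus $e_i\tau\le(2R)^{O(1)}m^{-R}h=O(h/R)$. Since $H(\bX)\le h$, inequality~\eqref{eq:claim} gives $H(\bX^-)=O(h/R)$. Conditioning and passing to a quotient do not increase entropy, so $H(\bX^+)\le h$. By Lemma~\ref{lem:chain},
\[
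mH(\bX)\le H(\bX^+)+H(\bX^-)+\tau\le h+O(h/R).
\]
As~$X_Q$ is fresh, this is the required bound.
\end{proof}

\section{From random walks to cosets}\label{sec:walk}

In this section we prove Theorem~\ref{thm:walk}. The entropy decays geometrically as the sums get shorter, so later stages can afford larger values of~$R$.

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Let~$C_0$ be a large constant. If $T<C_0$, we can take~$\Gamma$ to be a single point, since $\max\mu\ge\mu^{*T}(x)$. Otherwise, let~$a\ge0$ be the largest integer with $C_0m^a\le T$, and put $t_i=m^{a-i}$.

Let $V_1,\dots,V_T$ be independent samples from~$\mu$, conditioned on having sum~$x$. This sequence is exchangeable, and its relative entropy with respect to~$\mu^{\otimes T}$ is at most~$\ell$. Write~$S_t$ for a sum of~$t$ fresh terms. Such a sum is determined by the remaining terms, so
\[
H(S_{t_0})\le I(V_1,\dots,V_{t_0};V_{t_0+1},\dots,V_T)\le\ell.
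\]

We construct variables~$W_i$ drawn from initial segments of the sequence, and subgroups~$K_i$ determined by them. Let $h_i=H(S_{t_i}+K_i\mid W_i)$. Start with~$W_0$ constant and $K_0=0$, so that $h_0\le\ell$. For $1\le i\le a$, let $R_i=\lceil\epsilon i\rceil$. Here $\epsilon>0$ is a constant so small that the corresponding integer~$Q_i$ in Proposition~\ref{prop:step} is $O(1.5^i)$. Split the next~$Q_it_i$ fresh terms into blocks of length~$t_i$. Conditionally on each value of~$W_{i-1}$, the block sums form an exchangeable sequence in~$G/K_{i-1}$, and we apply the proposition to it. Append the resulting variable to~$W_{i-1}$ to get~$W_i$, and let $K_i/K_{i-1}$ be the resulting subgroup. Averaging over~$W_{i-1}$ gives
\[
h_i\le\big(1+O(1/i)\big)\frac{h_{i-1}}m\qquad\text{and}\qquad\E\log|K_i/K_{i-1}|\le Q_ih_{i-1}.
\]
The construction uses $\sum_iQ_it_i=O(t_0)$ terms in all. This is at most~$T/2$ if~$C_0$ is large enough.

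It follows that $h_i\le(i+1)^{O(1)}m^{-i}\ell$. Writing $W=W_a$ and $K=K_a$, and letting~$V$ be a fresh term, we obtain
\[
\E\log|K|=O(\ell)\qquad\text{and}\qquad H(V+K\mid W)\le(\log 2T)^{O(1)}\ell/T.
\]
Condition on all the terms that were used. By the chain rule, the fresh terms then have expected relative entropy at most~$\ell$ with respect to the product of copies of~$\mu$. There are at least~$T/2$ of them. By superadditivity and exchangeability, each has expected relative entropy at most~$2\ell/T$ with respect to~$\mu$. By convexity, the distribution~$\mu_W$ of~$V$ given~$W$ also satisfies $\E\,D(\mu_W\|\mu)\le2\ell/T$. Projecting to~$G/K$ gives
\[
\E\log\frac1{\mu(V+K)}\le H(V+K\mid W)+\E\,D(\mu_W\|\mu)\le(\log 2T)^{O(1)}\ell/T.
\]
By Markov's inequality, some outcome $\Gamma=V+K$ has both $\log|\Gamma|$ and $\log(1/\mu(\Gamma))$ at most three times their expectations.
\end{proof}

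We note a consequence for sets of very different sizes, which will not be needed later.

\begin{corollary}
Let $A,B$ be nonempty subsets of a group and let $L\ge2$. Suppose that $a+b=a'+b'$ has at least $|A|^2|B|/L$ solutions with $a,a'\in A$ and $b,b'\in B$. Let $T=2+\lfloor\log|B|/\log L\rfloor$. Then some coset of size $(L|B|)^{O(1)}$ contains at least $L^{-(\log 2T)^{O(1)}}|A|$ elements of~$A$.
\end{corollary}

\begin{proof}
Let~$\mu$ be the distribution of $a-a'$ for independent uniform $a,a'\in A$. Then $\ip{\mu*1_B}{1_B}\ge|B|/L$. Convolution with~$\mu$ is positive semidefinite, so Jensen's inequality gives $|B|^2\max\mu^{*T}\ge\ip{\mu^{*T}*1_B}{1_B}\ge|B|/L^T$. Apply Theorem~\ref{thm:walk} with $\ell=\log|B|+T\log L$, and then fix a suitable value of~$a'$.
\end{proof}

\section{From cosets to approximate duality}\label{sec:duality}

For a matrix~$M$ over~$\Z_m$, let $\bias(M)=|\E_{i,j}\,\omega^{M_{ij}}|$. Let~$G$ be the group generated by the columns of~$M$ and put $\rho(M)=\log|G|$. Row~$i$ defines the character $x\mapsto\omega^{x_i}$ of~$G$. These characters generate the dual group~$\widehat G$, and a character is determined by its values on the columns. So the rows generate a group isomorphic to~$\widehat G$, and~$\rho$ is invariant under transposition. It does not increase on passing to a submatrix, and it is subadditive. A matrix of inner products of vectors in~$\Z_m^n$ has $\rho\le n\log m$.

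With~$C$ as in Theorem~\ref{thm:walk}, put
\[
\Delta(r,b)=\sqrt{rb}\,\log^C(3+r/b).
\]

\begin{lemma}\label{lem:reduce}
Let $b\ge1$ and suppose that $\rho(M)\le r$ and $\bias(M)\ge e^{-b}$. Then there is a set of rows, or a set of columns, of density at least $\exp(-O(\Delta(r,b)))$, which forms a submatrix~$M'$ with $\rho(M')\le0.8r+\log m$.
\end{lemma}

\begin{proof}
We may assume that $r=\rho(M)=\log|G|$. Let~$\mu$ and~$\nu$ be the distributions of a random column in~$G$ and a random row in~$\widehat G$. A coset~$\Gamma$ generates a group of order at most~$m|\Gamma|$. So it is enough to find a coset of size at most~$e^{0.8r}$ whose measure under~$\mu$ or~$\nu$ is $\exp(-O(\Delta(r,b)))$.

Let~$J$ be a large integer constant. If $r=O(b)$, then the most frequent column will do, as it has measure at least~$e^{-r}$. We may therefore assume that there is a power of two $t\ge2^{J+1}$ with
\[
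\kappa:=4t^2b+\log4\le r/J.
\]
Take the largest such~$t$, so that~$t$ is within a constant factor of~$\sqrt{r/b}$.

Let~$\mu'$ be the distribution of the difference of two independent samples from~$\mu$, and define~$\nu'$ likewise. Let $X\sim\mu'^{*t}$ and $\xi\sim\nu'^{*t}$ be independent. Two applications of Jensen's inequality give
\begin{align*}
\E_{\chi\sim\nu}\E_X\,\chi(X)&=\E_{\chi\sim\nu}\big|\E_{x\sim\mu}\,\chi(x)\big|^{2t}\ge e^{-2tb},\\
\E\,\xi(X)&=\E_X\big|\E_{\chi\sim\nu}\,\chi(X)\big|^{2t}\ge e^{-4t^2b}=4e^{-\kappa}.
\end{align*}
Call a value of~$X$ or~$\xi$ \emph{heavy} if it has probability at least~$e^{-0.6r}$. The character table of~$G$ has operator norm~$e^{r/2}$. So pairs of values that are both not heavy contribute at most $e^{r/2}e^{-0.3r}e^{-0.3r}\le2e^{-\kappa}$ to $\E\,\xi(X)$. Hence one of $X,\xi$ is heavy with probability at least~$e^{-\kappa}$. By symmetry, assume that it is~$X$.

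Let $V_1,\dots,V_t$ be independent samples from~$\mu'$, conditioned on their sum being heavy. This sequence is exchangeable, its relative entropy with respect to~$\mu'^{\otimes t}$ is at most~$\kappa$, and its sum has entropy at most~$0.6r$. Any two disjoint blocks of it have mutual information at most~$\kappa$. The sum of a block has entropy at most~$0.6r$ given the other terms, and so it has entropy at most $0.6r+\kappa$.

For $0\le j\le J$, let~$g_j$ be the entropy of a sum of $2^{j-J}t$ terms. Some $j<J$ satisfies $g_{j+1}-g_j\le r/J$. Put $T=2^{j-J}t$ and let $A,B$ be the sums of two disjoint blocks of length~$T$. Lemma~\ref{lem:cover} applies with $\theta\le3\kappa+2r/J$. It gives a random coset~$\Gamma_0$ containing~$A$ with
\[
I(A;\Gamma_0)=O(r/J)\qquad\text{and}\qquad\E\log|\Gamma_0|\le0.6r+O(r/J)\le0.63r.
\]
Here and in the next two displays, the implied constants do not depend on~$J$. The distribution of~$A$ given~$\Gamma_0$ is supported on~$\Gamma_0$, so
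\[
\E\log\frac1{\mu'^{*T}(\Gamma_0)}\le\E\,D\big((A\mid\Gamma_0)\,\|\,\mu'^{*T}\big)=I(A;\Gamma_0)+D\big(A\,\|\,\mu'^{*T}\big)=O(r/J).
\]
By Markov's inequality, $\log|\Gamma_0|\le0.7r$ with probability at least~$1/10$. So we can fix a coset~$\Gamma_0$, of a subgroup~$K_0$, such that
\[
\log|K_0|\le0.7r\qquad\text{and}\qquad\mu'^{*T}(\Gamma_0)\ge e^{-O(r/J)}.
\]

Apply Theorem~\ref{thm:walk} to the image of~$\mu'$ in~$G/K_0$ and lift the resulting coset to~$G$. If~$J$ is large enough, this gives a coset~$\Gamma$ with $\log|\Gamma|\le0.8r$. Since~$T$ is within a constant factor of~$\sqrt{r/b}$, we have $\mu'(\Gamma)\ge\exp(-O(\Delta(r,b)))$. Finally, $\mu'(\Gamma)$ is an average of the $\mu$-measures of translates of~$\Gamma$, so one of these translates is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:duality}]
Suppose that $\rho(M)\le r$, where $r\ge10\log m$, and that $\bias(M)\ge e^{-b}$. We claim that~$M$ has a submatrix~$M'$ with
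\[
\rho(M')\le0.9r\qquad\text{and}\qquad\bias(M')\ge e^{-b}/2,
\]
whose sets of rows and columns both have density at least $\exp(-O(\Delta(r,b)+b))$.

Let~$|M|$ denote the number of entries of~$M$. Starting from~$M$, we repeatedly delete a strip of rows or columns. We continue for as long as the sum of~$\omega^{M_{ij}}$ over the remaining submatrix has absolute value at least $e^{-b}|M|/2$. While this holds, the remaining submatrix has bias at least~$e^{-b}/2$, and its sets of rows and columns have density at least~$e^{-b}/2$. The strip that we delete is the one that Lemma~\ref{lem:reduce} finds in it. Each strip thus has the required densities and has $\rho\le0.9r$. When the process stops, the sum over all the strips has absolute value at least $e^{-b}|M|/2$. The strips are disjoint, so one of them has bias at least~$e^{-b}/2$. This proves the claim.

Apply the claim repeatedly, starting from the matrix $(\ip uv)_{u\in U,v\in V}$ and $r=n\log m$. After~$i$ steps we have $\rho\le0.9^ir$ and bias at least~$e^{-b-i}$. Stop as soon as $0.9^ir\le b+10\log m$. This takes $O(\log(3+r/b))$ steps, and no steps at all if $b\ge r$. Since
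\[
\Delta(0.9^ir,b+i)\le0.95^i\sqrt{i+1}\,\Delta(r,b),
\]
the total loss in density is $\exp(-\sqrt{rb}\,\log^{O(1)}(3+r/b))$. The final matrix has $\rho\le\min(r,b+10\log m)=O(\sqrt{rb})$, and it has at most~$e^\rho$ distinct rows and~$e^\rho$ distinct columns. The copies of its most frequent row and its most frequent column form a constant submatrix of the required size.
\end{proof}

\section{From approximate duality to code lower bounds}\label{sec:codes}

Both of our bounds are instances of the following statement.

\begin{lemma}\label{lem:diagonal}
Let $r\ge1$ and let $M^{(1)},\dots,M^{(q)}$ be $k\times k$ matrices over~$\Z_m$ with $\rho(M^{(l)})\le r$. Suppose that they all vanish at $(i,j)$ exactly when $i=j$. Then $\log k=O(\Delta(r,1))$.
\end{lemma}

\begin{proof}
For $\lambda\in\Z_m^q$, let $M_\lambda=\sum_l\lambda_lM^{(l)}$, so that $\rho(M_\lambda)\le qr$. For $S\subseteq[k]$, let $M_\lambda[S]$ be the restriction of~$M_\lambda$ to $S\times S$. We start with $S=[k]$ and shrink~$S$ until $|S|<2m^q$. While $|S|\ge2m^q$, orthogonality of characters gives
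\[
\sum_{\lambda\in\Z_m^q}\E_{i,j\in S}\,\omega^{(M_\lambda)_{ij}}=\frac{m^q}{|S|}\le\frac12.
\]
Every~$\lambda$ with $M_\lambda[S]=0$ contributes~$1$ to this sum, and $\lambda=0$ is one of them. So there is a~$\lambda$ with $M_\lambda[S]\ne0$ and $\bias(M_\lambda[S])\ge1/(2m^q)$. Put $\rho=\rho(M_\lambda[S])$.

If $\rho\ge10\log m$, replace~$S$ by the set of indices given by Lemma~\ref{lem:reduce}. Then $\log|S|$ falls by at most $O(\Delta(\rho,1))$, and $\rho(M_\lambda[S])$ falls to at most~$0.9\rho$. Otherwise, replace~$S$ by the set of indices of the most frequent row of~$M_\lambda[S]$. Then $\log|S|$ falls by at most $10\log m$. The new $M_\lambda[S]$ has equal rows and zero diagonal, so it is zero.

None of the numbers $\rho(M_\lambda[S])$ ever increases. So for each~$\lambda$, the losses in steps of the first kind are dominated by a geometric series, and there is at most one step of the second kind. Hence the process stops, and
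\[
\log k\le\log(2m^q)+m^q\cdot O(\Delta(qr,1))=O(\Delta(r,1)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mv}]
Apply Lemma~\ref{lem:diagonal} to the single matrix $(\ip{u_i}{v_j})$, with $r=n\log m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codes}]
For each $i\in[k]$, there are coordinates $y_{i,1},\dots,y_{i,q}$ of the codeword that determine~$a_i$. Otherwise, by linearity, the decoder's view of the encoding of a uniformly random message would be independent of~$a_i$, and it would succeed with probability at most $1/|\F|\le1/2$. Define
\[
M^{(l)}_{ij}=\ip{u_j-u_i}{x_{y_{i,l}}}.
\]
These are inner products of vectors in~$\Z_m^{n+1}$, and they vanish when $i=j$. Suppose that they all vanish at some $(i,j)$ with $i\ne j$. Then the encodings of the $i$th and $j$th unit vectors agree at $y_{i,1},\dots,y_{i,q}$, although these two messages differ in their $i$th symbol. This is impossible, so Lemma~\ref{lem:diagonal} gives $\log k\le\tilde O(\sqrt n)$. Since $n\log m\le\log N$, the theorem follows.
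\end{proof}

The exponent~$1/2$ in Theorem~\ref{thm:duality} cannot be improved. A better exponent in Theorem~\ref{thm:mv} would therefore have to come from a different use of the matching property.

\begin{question}
For fixed~$m$, does every matching vector family in~$\Z_m^n$ have size $\exp(n^{o(1)})$?
\end{question}

The logarithmic loss in Theorem~\ref{thm:walk} is the product of the factors $1+O(1/i)$ from Section~\ref{sec:walk}. We do not know whether it is needed.

\begin{question}
Does Theorem~\ref{thm:walk} hold with $\mu(\Gamma)\ge\exp(-O(\ell/T))$?
\end{question}

\end{document}
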